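# Efficiency Without Consistency: Debiased Ridge Regression and the Information Bound in Proportional Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the number of covariates is proportional to the sample size and nothing is sparse, regression vectors cannot be estimated consistently. Treatment effects, noise variances, signal strengths and single coefficients can still be estimated at rate $\sqrt n$, but the smallest possible variance has been unknown. We determine it for Gaussian designs with known covariance and log-concave responses that depend on finitely many indices, for every limit $p/n\to\gamma\in(0,\infty)$. We prove a Gaussian approximation theorem for the score under a ridge-penalized posterior. From it we derive a local asymptotic minimax bound and a convolution theorem, with an explicit information matrix. One debiasing step attains the bound. The results include the average treatment effect with a logistic propensity score and linear outcomes, also when $p>n$ and when the covariate mean is unknown.

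## 1 Introduction

Efficiency theory tells a statistician when to stop looking for a better estimator. Its standard versions, including those for sparse regression (Janková and van de Geer [1]), concern models whose nuisance parameters can be estimated consistently. This fails when a dense regression vector has dimension $p$ proportional to the sample size $n$.

Many low-dimensional parameters remain estimable in this regime. Dicker [2] and Dicker and Erdogdu [3] treated the noise variance and the signal strength. Sur and Candès [4], Bellec and Zhang [5], and Celentano and Montanari [6] treated single coefficients. Jiang et al. [7], Celentano and Wainwright [8], and Chen et al. [9] treated causal effects and missing data. The survey of Maleki et al. [10] poses the question left by this work: which estimator is optimal?

The available optimality results answer other questions. Verzelen and Gassiat [11], Kong and Valiant [12], and Lu [13] study rates of convergence. Bean et al. [14] optimize within a class of M-estimators. Dicker [15] and Barbier et al. [16] find the exact risk for the whole regression vector. We know of no lower bound over all estimators that gives the sharp variance of a treatment effect, or of the signal strength in logistic regression, in this regime.

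There are three obstacles.

1. *The classical bound is too small.* It treats the directions of the regression vectors as known up to a vanishing error.

2. *The likelihood that should replace the classical one is an integral of dimension proportional to $n$.* Outside linear models it has no closed form, and the integrand does not concentrate at a point.

3. *Existing evaluations of this integral are too coarse.* They give its logarithm up to $o(n)$ [16, 17]. Efficiency depends on log-likelihood ratios up to $o_p(1)$.

Our approach has parallels with the method of Zhang and Politis [18]. They keep the ridge fit, correct its bias in one step, and approximate the remaining error by a Gaussian vector. For prediction they use a *hybrid* law, which combines the actual distribution of a new response with a Gaussian estimation error. In their setting the estimation error vanishes. Here it does not, and there is no sparsity to threshold. We show that the hybrid law still describes a left-out observation, and that it also describes how the prediction reacts to a perturbation of the fit. These reactions satisfy a finite linear system, whose solution is the information matrix.

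This yields an explicit efficiency bound and a debiased estimator that attains it. It settles the question of [10] for Gaussian designs with known covariance and smooth log-concave response models.

Several tools come from elsewhere. Moreira [19] used invariance to obtain efficient estimators in Gaussian models with incidental parameters. Dicker and Erdogdu [3] passed from random to fixed coefficients in the linear model. Le Cam and Yang [20] studied local asymptotic normality under loss of information. The leave-one-out analysis of log-concave measures is the cavity method of Talagrand [21]; see also Barbier et al. [22]. The leading term of our Lemma 2 is a known limit theorem for random projections (Reeves [23]), and equation (3) is the fixed-point equation of [16, 17].

Section 2 gives the assumptions and defines the bound. Section 3 states the Gaussian approximation theorem, Section 4 the lower bound, and Section 5 the efficient estimator. Section 6 works out examples and Section 7 concludes. Proofs are in the appendices.

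## 2 Preliminaries

We observe $n$ independent pairs from the model
$$X_i\sim N(0,I_p),\qquad Y_i\mid X_i\sim f_\theta(y\mid B^TX_i)\,\nu(dy). \tag{1}$$
A known nonsingular covariance reduces to this case by whitening. The response has fixed dimension. It may include a treatment indicator or a few distinguished covariates. The parameter $\theta$ ranges over an open Euclidean set. The $p\times k$ matrix $B$ is arbitrary, subject to $Q=B^TB\succ0$.

We estimate functions of $\vartheta=(\theta,Q)\in\Theta\subset\mathbf R^d$, where $Q$ is represented by its upper triangle. Let $\mathcal P_\vartheta$ be the set of laws of the sample as $B$ ranges over all solutions of $B^TB=Q$. Write $X$ for the $n\times p$ design matrix, and put
$$\ell_\vartheta(y,u)=\log f_\theta(y\mid Q^{1/2}u),\qquad \dot\ell=\nabla_\vartheta\ell,\qquad g=\nabla_u\ell .$$

Matrix norms are Frobenius norms unless marked otherwise, and transposes do not conjugate. A function $\phi_\vartheta(y,u)$ is *tempered* if it is smooth in $(\vartheta,u)$, and it and each of these derivatives is bounded by a polynomial in $|y|+|u|$, locally uniformly in $\vartheta$.

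**Assumptions**

1. $p/n\to\gamma\in(0,\infty)$, while $k$, $d$ and the family $f_\theta$ are fixed.

2. $\ell_\vartheta(y,u)$ is concave in $u$.

3. $\ell$ is tempered. Locally uniformly in $\vartheta$, it is bounded above, and each moment $\int|y|^re^{\ell_\vartheta(y,u)}\nu(dy)$ is bounded by a polynomial in $|u|$.

4. If $u\sim N(0,I_k)$ and $Y\mid u$ has density $e^{\ell_\vartheta(\cdot,u)}$, then $\operatorname{Cov}(\mathbf E[u\mid Y])\succ0$.

5. There is a pilot estimator $\check\vartheta$, a function of $(XX^T,Y)$, with $\check\vartheta-\vartheta=O_p(n^{-1/2})$ uniformly over $\mathcal P_\vartheta$ and over compact sets of $\vartheta$.

**Remark 1.** Assumption 4 says that every index is correlated with some function of the response. Assumption 5 asks only for the correct rate. Section 6 verifies both by the method of moments.

With $(u,Y)$ as in Assumption 4, let $J_0=\mathbf E\dot\ell\dot\ell^T$. This is the information when the directions $BQ^{-1/2}$ are known.

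For a matrix $0\preceq V\preceq I_k$, define the *hybrid model* by
$$\omega\sim N(0,I-V),\qquad u=\omega+V^{1/2}\xi,\qquad Y\mid u\sim e^{\ell_\vartheta(y,u)}\nu(dy), \tag{2}$$
where $\xi$ is an independent standard normal vector. Here $\omega$ represents a prediction and $V^{1/2}\xi$ its error. Denote expectation in (2) by $\mathbf E_*$. The log-density of $Y$ given $\omega$ is
$$L(y,\omega,V,\vartheta)=\log\mathbf E_\xi\exp\ell_\vartheta(y,\omega+V^{1/2}\xi).$$
Subscripts on $L$ denote derivatives. The heat equation gives $L_V=\frac12(L_{\omega\omega}+L_\omega L_\omega^T)$. Put $K(V)=\mathbf E_*L_\omega L_\omega^T$.

**Lemma 1.** *Under Assumptions 2 to 4, the equation*
$$V^{-1}=I+\gamma^{-1}K(V) \tag{3}$$
*has exactly one solution with $0\prec V\preceq I$. It satisfies $q:=I-V\succ0$.*

From now on $V$ is this solution. For $h\in\mathbf R^d$, a $k\times k$ matrix $\Lambda$ and a symmetric $k\times k$ matrix $v$, define
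$$\tau=h^TL_\vartheta+\omega^T\Lambda L_\omega+\operatorname{tr}(vL_V), \tag{4}$$
$$\Pi(\Lambda,v)=\operatorname{tr}\Big\{\Lambda^Tq\big(\Lambda-V\Lambda V^{-1}+2vV^{-1}\big)+v^2V^{-1}-\tfrac12(vV^{-1})^2\Big\}. \tag{5}$$
Stack the coordinates of $(\Lambda,v)$ in a vector $z$, and write
$$\mathcal J_h(\Lambda,v):=\mathbf E_*\tau^2+\gamma\Pi(\Lambda,v)=h^TJ_1h+2z^TJ_2h+z^TJ_3z,$$
with $J_1$ and $J_3$ symmetric. Let $\Omega$ be the covariance matrix of $(0,Q^{1/2}\xi\xi^TQ^{1/2})\in\mathbf R^d$. The information matrix and the efficiency bound are
$$J=J_1-J_2^TJ_3^+J_2,\qquad \mathcal V=J^{-1}-\gamma^{-1}\Omega , \tag{6}$$
where $J_3^+$ is the Moore–Penrose inverse. All the integrals involved have dimension independent of $n$ and $p$.

**Remark 2.** The matrix $J_3$ is indefinite even in the linear model. Thus (6) is not the usual projection of a score away from nuisance scores.

## 3 The Gaussian approximation theorem

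Let $W$ be a $p\times k$ matrix with independent $N(0,1/p)$ entries. Let $\bar P_\vartheta$ be the law of the sample when $B=WQ^{1/2}$. This mixture is an auxiliary device; Sections 4 and 5 return to deterministic $B$. The posterior density of $W$ is proportional to the ridge-penalized likelihood
$$\exp\Big\{\sum_{i=1}^n\ell_\vartheta(Y_i,u_i)-\frac p2\|W\|^2\Big\},\qquad u_i=W^TX_i. \tag{7}$$
Write $\langle\cdot\rangle$ for its expectation, and define
$$\widehat W=\langle W\rangle,\qquad V_n=\langle(W-\widehat W)^T(W-\widehat W)\rangle,$$
$$\Delta=n^{-1/2}\sum_{i=1}^n\dot\ell_\vartheta(Y_i,u_i),\qquad S_n(\vartheta)=\langle\Delta\rangle. \tag{8}$$

**Theorem 1.** *Let Assumptions 1 to 4 hold. For every $h$, the quadratic $\mathcal J_h$ has a stationary point, and its value there is $h^TJh$. The matrix $J$ is continuous in $\vartheta$.*

*Let $\vartheta_n\to\vartheta\in\Theta$, and evaluate (7) and (8) at $\vartheta_n$. Under $\bar P_{\vartheta_n}$:*

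*1. $V_n\to_pV$, and for every $t\in\mathbf R^d$,*
$$\big\langle e^{\mathrm it^T(\Delta-S_n)}\big\rangle\to_p e^{-t^T(J_0-J)t/2}. \tag{9}$$

*2. $S_n\Rightarrow N(0,J)$, and for every bounded sequence $h_n$,*
$$\log\frac{d\bar P_{\vartheta_n+h_n/\sqrt n}}{d\bar P_{\vartheta_n}}=h_n^TS_n-\tfrac12h_n^TJh_n+o_p(1). \tag{10}$$

Since $V\succ0$, even the Bayes estimator of $W$ is inconsistent. The likelihood for $\vartheta$ is nevertheless locally Gaussian.

## 4 The efficiency bound

Let $\psi:\Theta\to\mathbf R$ be continuously differentiable, with gradient $\dot\psi$.

**Definition 1 (Regular estimator).** An estimator $T_n$ is *regular* at $\vartheta$ if $\sqrt n\{T_n-\psi(\vartheta+h/\sqrt n)\}$ has one and the same limit law for all $h$ and all sequences $P_n\in\mathcal P_{\vartheta+h/\sqrt n}$.

**Theorem 2.** *Under Assumptions 1 to 5, $J$ and $\mathcal V$ are positive definite. Put $\sigma_\psi^2=\dot\psi^T\mathcal V\dot\psi$.*

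*1. For every sequence of estimators $T_n$ and every continuous nondecreasing loss $w:[0,\infty)\to[0,\infty)$,*
$$\lim_{c\to\infty}\liminf_{n\to\infty}\ \sup_{|\vartheta'-\vartheta|\le c/\sqrt n}\ \sup_{P\in\mathcal P_{\vartheta'}}\mathbf E_P\,w\big(\sqrt n\,|T_n-\psi(\vartheta')|\big)\ \ge\ \mathbf E\,w\big(|N(0,\sigma_\psi^2)|\big). \tag{11}$$

*2. The limit law of every regular estimator is the convolution of $N(0,\sigma_\psi^2)$ with a probability measure.*

The supremum is local in $\vartheta$ and ranges over all directions of $B$, which the data cannot locate. No invariance or computational restriction is imposed on $T_n$.

## 5 Debiasing and efficient inference

**Algorithm 1 (Debiased ridge inference)**

**Input:** The sample, the pilot $\check\vartheta$, a number of draws $N_n\to\infty$, and a level $1-\alpha$.

1. Round $\check\vartheta$ to the grid $n^{-1/2}\mathbf Z^d$. If it falls outside $\Theta$, replace it by a fixed point of $\Theta$.

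2. Draw $N_n$ independent matrices from (7) at $\check\vartheta$. Let $\widehat S$ be the average of $\Delta$ over the draws. If $S_n(\check\vartheta)$ has a closed form, use it instead.

3. Solve (3), compute (6), and set
$$\widehat\vartheta=\check\vartheta+n^{-1/2}J(\check\vartheta)^{-1}\widehat S. \tag{12}$$

4. Report $\psi(\widehat\vartheta)\pm z_{1-\alpha/2}\,\sigma_\psi(\check\vartheta)/\sqrt n$, where $z_{1-\alpha/2}$ is the standard normal quantile.

**Theorem 3.** *Under Assumptions 1 to 5, for all $\vartheta_n\to\vartheta\in\Theta$ and all $P_n\in\mathcal P_{\vartheta_n}$,*
$$\sqrt n(\widehat\vartheta-\vartheta_n)\Rightarrow N(0,\mathcal V)\quad\text{under }P_n .$$
*Hence $\psi(\widehat\vartheta)$ is regular and attains (11) for bounded $w$. If $\dot\psi\ne0$, the interval has limiting coverage $1-\alpha$ along all these sequences.*

In the examples below $\nabla_u^2\ell$ is bounded, so (7) is strongly log-concave with condition number $O_p(1)$. Taking $N_n=n$, the draws can be produced in polynomial time with joint total variation error $o(1)$ (Dalalyan [24]). This error does not affect Theorem 3.

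We next allow an unknown covariate mean.

**Additional assumption**

6. The parameter $\theta$ contains a free intercept $c\in\mathbf R^k$, and $f_\theta(y\mid x)$ depends on $(c,x)$ only through $c+x$.

Let $\Gamma$ be the $d\times k$ matrix that equals $Q^{1/2}$ in the rows of $c$ and is zero elsewhere.

**Theorem 4.** *Let Assumptions 1 to 6 hold for model (1). Suppose that only $(X_i+\mu,Y_i)$ is observed, with $\mu\in\mathbf R^p$ unknown, and enlarge $\mathcal P_\vartheta$ to include every $\mu$. Then Theorem 2 holds with $\mathcal V$ replaced by*
$$\mathcal V+\Gamma q\Gamma^T .$$
*A modification of (12), given in Appendix D, satisfies Theorem 3 with this matrix.*

## 6 Examples

Assumptions 2 and 3 are immediate in the following models. For the other assumptions we use moments, as in [2, 9]. If $\phi,\phi'$ are polynomials, then
$$\frac1{n(n-1)}\sum_{i\ne j}\phi(Y_i)\phi'(Y_j)X_i^TX_j$$
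is unbiased for $\mathbf E[\phi X_1]^T\mathbf E[\phi'X_1]$, with variance $O(1/n+p/n^2)$. Assumption 5 therefore holds if $\vartheta$ is a smooth function of finitely many such inner products and means $\mathbf E\phi$. Assumption 4 holds if the vectors $\mathbf E[\phi X_1]$ span the column space of $B$. Below, $\varepsilon$ is independent standard normal noise.

**Observational studies.** Let $Y=(Z,y)$, where $Z$ is a binary treatment and
$$P(Z=1\mid X_1)=\operatorname{expit}(c_2+\beta_2^TX_1),\qquad y=c_Z+\beta_Z^TX_1+\sigma_Z\varepsilon .$$
Here $B=(\beta_0,\beta_1,\beta_2)$, and the average treatment effect is $\psi=c_1-c_0$.

Put $x=\beta_2^TX_1/|\beta_2|$ and $Z_j=\mathbf 1_{Z=j}$. For $j=0,1$, write $\beta_j=b_j\beta_2/|\beta_2|+\beta_j^\perp$ with $\beta_j^\perp\perp\beta_2$. The parameters are recovered smoothly from moments in four steps.

- The vector $\mathbf E[ZX_1]$ is a positive multiple of $\beta_2$, of length $\mathbf E[Zx]$. The map $(c_2,|\beta_2|)\mapsto\mathbf E[Z(1,x)]$ is the gradient of a function with positive definite Hessian, so it has a smooth inverse.
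- The inner product of $\mathbf E[Z_jyX_1]$ with $\mathbf E[ZX_1]$ gives $\mathbf E[Z_jyx]$. Regression of $y$ on $(1,x)$ within arm $j$ then gives $(c_j,b_j)$.
- The part of $\mathbf E[Z_jyX_1]$ orthogonal to $\beta_2$ is $\mathbf E[Z_j]\beta_j^\perp$. This gives the rest of $Q$ and verifies Assumption 4.
- Finally, $\mathbf E[Z_jy^2]$ gives $\sigma_j^2$.

Since $\dot\psi^T\Omega\dot\psi=0$, the smallest asymptotic variance for the treatment effect is
$$\dot\psi^TJ^{-1}\dot\psi+(-1,1,0)\,Q^{1/2}qQ^{1/2}\,(-1,1,0)^T .$$
The second term is absent when the covariate mean is known. The first step alone verifies the assumptions for logistic regression, so the theorems also cover its intercept and signal strength.

**Randomized trials.** Suppose instead that $P(Z=j\mid X_1)=\pi_j\in(0,1)$ is known, and $B=(\beta_0,\beta_1)$. The identities $\mathbf E[Z_jyX_1]=\pi_j\beta_j$ and the first two moments of $y$ in each arm verify the assumptions. With $R=Q^{1/2}VQ^{1/2}$ and $e_j=\sigma_j^2+R_{jj}$, equation (3) becomes
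$$R^{-1}=Q^{-1}+\gamma^{-1}\operatorname{diag}(\pi_0/e_0,\pi_1/e_1).$$
Change the signs of $\omega$ and of the residual simultaneously. The intercept scores are odd under this change, and all other scores in (4) are even. The bound with unknown covariate mean is therefore
$$\frac{e_0}{\pi_0}+\frac{e_1}{\pi_1}+(-1,1)(Q-R)(-1,1)^T .$$

**Linear regression.** Let $Y=(x_0,y)$ and $y=bx_0+\beta^TX_1+\sigma\varepsilon$, where $x_0$ is a further independent standard normal covariate. After a rotation, $b$ can be any prescribed unit contrast. The parameters are $b=\mathbf Ex_0y$, $\rho=|\beta|^2=|\mathbf EyX_1|^2$ and $\sigma^2=\mathbf Ey^2-b^2-\rho$.

In the hybrid model, $y$ is conditionally $N(bx_0+\sqrt\rho\,\omega,e)$ with $e=\sigma^2+\rho V$. Equation (3) reads $\rho V=\gamma qe$. Put $r=h_\rho/\rho$ and $s=h_{\sigma^2}/e+\gamma qr$. Then
$$\mathcal J_h=\frac{h_b^2}e+\frac12\Big(s+\frac{\gamma qv}V\Big)^2+\frac\gamma V\Big\{q^2\Big(\Lambda+\frac r2\Big)^2+2q\Lambda v+v^2-\frac{v^2}{2V}\Big\}.$$
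Its stationary value is
$$h^TJh=\frac{h_b^2}e+\frac{s^2}2+\frac{\gamma q^2(s-r)^2}{2(1-\gamma q^2)} .$$
Hence the bounds for $b$, $\sigma^2$ and $\rho$ are, respectively,
$$e,\qquad 2e^2(1+\gamma-2\gamma q),\qquad \frac{2\rho^2}\gamma\,(q^{-2}-1).$$

Let $\widehat\beta$ be the ridge regression of $y-\check bx_0$ on $X$ with penalty $p\check\sigma^2/\check\rho$. The first coordinate of (12) is the debiased ridge estimator
$$\widehat b=\check b+\frac{\check e}{n\check\sigma^2}\sum_{i=1}^nx_{0i}\big(y_i-\check bx_{0i}-X_i^T\widehat\beta\big).$$
The other coordinates are a scoring step for the random-effects likelihood used in [3].

## 7 Conclusion

Consistent estimation of the regression vectors is not needed for an exact efficiency theory. In model (1), the optimal variance is determined by the scores of a finite-dimensional hybrid model, and one debiasing step attains it. The proofs use a Gaussian design with known covariance, a log-concave parametric response, and linearly independent regression vectors. Sharp bounds without these conditions are not obtained here.

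## A Auxiliary lemmas

For tempered $F$ and $\phi$, put
$$\mathcal S_VF=\mathbf E_\xi F(y,\omega+V^{1/2}\xi),\qquad \bar\phi=\mathcal S_V(\phi e^\ell)/\mathcal S_V(e^\ell).$$
Thus $\bar\phi=\mathbf E_*[\phi\mid Y,\omega]$. Derivatives of $L$ are polynomials in such conditional means, so they have all moments. Assumption 3 justifies the differentiations under integrals below.

Differentiation and Gaussian integration by parts give
$$\overline{\dot\ell}=L_\vartheta,\qquad\bar g=L_\omega,\qquad\bar u=\omega+VL_\omega,\qquad\overline{ug^T}-\bar u\bar g^T=VL_{\omega\omega}. \tag{13}$$
Since $\int e^Ld\nu=1$, any partial derivatives $\partial,\partial'$ in $(\vartheta,\omega,V)$ satisfy
$$\mathbf E_*[\partial L\mid\omega]=0,\qquad \mathbf E_*[\partial\partial'L\mid\omega]=-\mathbf E_*[\partial L\,\partial'L\mid\omega]. \tag{14}$$

**Proof of Lemma 1.** Put $H=-L_{\omega\omega}$, so that $K=\mathbf E_*H$. Gaussian smoothing preserves log-concavity, so $H\succeq0$. Also
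$$H=V^{-1}-V^{-1}\operatorname{Cov}_*(u\mid Y,\omega)V^{-1}\preceq V^{-1}.$$
Consequently $HVH\preceq H$.

Consider a path $V_s=V_0-sM$ with $M\succeq0$. The operator $\mathcal G=\partial_s+\frac12\operatorname{tr}(M\nabla_\omega^2)$ annihilates $e^L$ and $\nabla_\omega e^L$. The chain rule gives $\mathcal G(e^LL_\omega L_\omega^T)=e^LHMH$. Integrating in $y$ and against the law $N(0,I-V_s)$ of $\omega$, we obtain
$$\frac d{ds}K(V_s)=\mathbf E_*[HMH].$$
Thus $K$ is decreasing in the matrix order. Moreover, $\frac d{dc}\{cK(cV)\}=\mathbf E_*[H-cHVH]\succeq0$, with $H$ and $\mathbf E_*$ evaluated at $cV$. Hence $K(cV)\preceq K(V)/c$ for $0<c\le1$.

We finish with the scaling argument of [25]. Starting from $I$, the iterates of $V\mapsto(I+K(V)/\gamma)^{-1}$ decrease. They stay away from singular matrices because $K\preceq\mathbf E_*gg^T$. Their limit solves (3).

Let $V_1,V_2$ be solutions, and let $c$ be the largest number with $cV_1\preceq V_2$. If $c<1$, then
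$$V_2^{-1}\preceq I+K(V_1)/(c\gamma)\prec(cV_1)^{-1},$$
which contradicts maximality. So $V_1\preceq V_2$, and equality follows by symmetry. Finally, $K(V)\succeq K(I)=\operatorname{Cov}(\mathbf E[u\mid Y])\succ0$, so $V\prec I$. ∎

The next lemma adds first-order corrections to the Gaussian approximation. We need them because the lemma will be applied to a weight $H$ of size $\sqrt n$.

**Lemma 2.** *Let $\langle\cdot\rangle$ be a law on $p\times k$ matrices whose log-density is $-p\|W\|^2/2$ plus a concave function, and let $\|\cdot\|_r$ be its $L^r$ norm. For a function $H(W)$, put*
$$\widetilde W=W-\langle W\rangle,\quad V_0=\langle\widetilde W^T\widetilde W\rangle,\quad D_H=\langle\widetilde WH\rangle,\quad v_H=\langle(\widetilde W^T\widetilde W-V_0)H\rangle .$$
*Then $V_0\preceq I$ and $\|D_H\|+\|v_H\|\le Cp^{-1/2}\|H\|_2$. For $x\sim N(0,I_p)$ and $s\in\mathbf R^k$,*
$$\big\langle e^{\mathrm is^T\widetilde W^Tx}H\big\rangle=e^{-s^TV_0s/2}\Big\{\langle H\rangle+\mathrm is^TD_H^Tx-\tfrac12s^Tv_Hs\Big\}+\mathrm{err}(s,x),$$
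*where*
$$(\mathbf E_x|\mathrm{err}|^2)^{1/2}\le C(1+|s|)^C\big(p^{-1/2}|\langle H\rangle|+p^{-3/4}\|H\|_4\big).$$
*The constant $C$ depends only on $k$.*

**Proof.** The Brascamp–Lieb inequality [26] is the case $r=2$, $C_2=1$ of
$$\|F-\langle F\rangle\|_r\le C_rp^{-1/2}\,\||\nabla F|\|_r. \tag{15}$$
The cases $r=4,8$ follow by applying it to $|F-\langle F\rangle|^{r/2}$ and using Hölder's inequality.

We may take $H$ real. Below, $O(\cdot)$ hides factors polynomial in $|s|$. Put $w=\widetilde Ws$, let $w'$ be an independent copy, and let $m=s^TV_0s$. From (15) we get $\langle ww^T\rangle\preceq|s|^2I_p/p$ and $\langle\|\widetilde W\|^8\rangle\le C$. Applying (15) again gives
$$\big\||w|^2-m\big\|_8+\|w^Tw'\|_8=O(p^{-1/2}),\qquad \operatorname{Var}(w^TMw)=O(p^{-2})\|M\|^2 .$$
The bounds on $V_0$, $D_H$ and $v_H$ follow from (15) and Cauchy–Schwarz.

Write $e^{\mathrm iw^Tx}=e^{-|w|^2/2}\{1+\mathrm iw^Tx+r_w(x)\}$. Then
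$$\mathbf E_x\,r_w\overline{r_{w'}}=e^{w^Tw'}-1-w^Tw'.$$
For the constant term, expand $e^{-|w|^2/2}$ to first order around $|w|^2=m$. The error is $O(p^{-1})\|H\|_2$. For the linear term,
$$\big|\langle w(e^{-|w|^2/2}-e^{-m/2})H\rangle\big|\le|s|p^{-1/2}\big\|(e^{-|w|^2/2}-e^{-m/2})H\big\|_2=O(p^{-1})\|H\|_4 .$$

For the last term, put $H_1=e^{-|w|^2/2}H$. Since $|w^Tw'|\le(|w|^2+|w'|^2)/2$, Taylor's formula gives
$$\mathbf E_x|\langle r_wH_1\rangle|^2\le\tfrac12\|\langle ww^TH_1\rangle\|^2+\|w^Tw'\|_6^3\,\|H\|_2^2 .$$
The second summand is $O(p^{-3/2})\|H\|_2^2$. The variance bound for quadratic forms gives
$$\|\langle ww^TH_1\rangle\|\le\|\langle ww^T\rangle\|\,|\langle H_1\rangle|+O(p^{-1})\|H\|_2 .$$
Here $\|\langle ww^T\rangle\|=O(p^{-1/2})$ and $|\langle H_1\rangle|\le|\langle H\rangle|+O(p^{-1/2})\|H\|_2$. Adding the three errors proves the lemma. ∎

## B Proof of the theorem in Section 3

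We work under $\bar P_{\vartheta_n}$ and write $\phi_i=\phi_{\vartheta_n}(Y_i,u_i)$. Covariances are posterior covariances. A posterior draw has the same joint law with the data as the generating matrix. Hence $\mathbf E\langle|\phi_i|^r\rangle$ and $\mathbf E\langle|\Delta|^r\rangle$ are bounded for every $r$ and every tempered $\phi$. The central limit theorem, applied conditionally on $W$, gives $\Delta\Rightarrow N(0,J_0)$.

Fix $t\in\mathbf R^d$ and define
$$G=e^{\mathrm it^T\Delta},\qquad A=\sqrt n\,(G-\langle G\rangle),\qquad\kappa_n=\mathrm i\langle G\rangle,$$
$$D=\langle WA\rangle,\qquad a_n=\widehat W^TD,\qquad v_n=\langle(W-\widehat W)^T(W-\widehat W)A\rangle .$$
By Lemma 2, $\|D\|$ and $\|v_n\|$ are bounded. For tempered $\phi$, put
$$\mathsf d\phi_i=\langle\phi_iA\rangle+\mathrm i\langle G\,(t\cdot\nabla_\vartheta)\phi_i\rangle .$$

**Step 1: Exact identities.** Integration by parts in (7) gives
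$$\Big\langle\Big(pW-\sum_iX_ig_i^T\Big)H\Big\rangle=\langle\nabla_WH\rangle .$$
Taking $H=1$ and $H=A$ gives $p\widehat W=\sum_iX_i\langle g_i\rangle^T$ and $pD=\sum_iX_i(\mathsf dg_i)^T$. Therefore
$$pa_n=\sum_i\langle u_i\rangle(\mathsf dg_i)^T=\sum_i\langle g_i\rangle(\mathsf du_i)^T. \tag{16}$$
Take for $H$ the entries of $W-\widehat W$, and sum over the row index. This gives
$$pV_n=pI+\sum_i\operatorname{Cov}(u_i,g_i). \tag{17}$$
Doing the same with $(W-\widehat W)A$ gives
$$p(v_n+a_n^T)=\sum_i\{\mathsf d(ug^T)_i-\langle u_i\rangle(\mathsf dg_i)^T\}.$$
Subtracting the transpose of the last expression in (16), we obtain
$$pv_n=\sum_i\big\{\mathsf d(ug^T)_i-\langle u_i\rangle(\mathsf dg_i)^T-(\mathsf du_i)\langle g_i\rangle^T\big\}. \tag{18}$$

**Step 2: Leaving one observation out.** A subscript $-$ marks objects computed from the first $n-1$ observations, with the factors $\sqrt n$ unchanged. Put $\omega_n=\widehat W_-^TX_n$ and $\eta_n=D_-^TX_n$. In this step, hybrid quantities are evaluated at $(Y_n,\omega_n,V_-,\vartheta_n)$.

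Let $F$ be tempered. Let $H$ depend only on $W$ and the first $n-1$ observations, with $\langle H\rangle_-=O_p(1)$ and $\langle|H|^4\rangle_-^{1/4}=O_p(\sqrt n)$. We claim that
$$\langle F_nH\rangle_-=\big\{\langle H\rangle_-+(D_H^TX_n)\cdot\nabla_\omega+v_H\cdot\nabla_V\big\}\mathcal S_VF+o_p(1). \tag{19}$$

To prove this, cut $F(Y_n,\cdot)$ off smoothly at $|u|=n^\epsilon$, and let $\widehat F$ be the Fourier transform of the result. By Fourier inversion and Lemma 2, the error for the truncated function is at most
$$C\sup_s(1+|s|)^m|\widehat F(s)|\cdot\int(1+|s|)^{-m}|\mathrm{err}(s,X_n)|\,ds .$$
For a large fixed $m$, the integral is $O_p(n^{-1/4})$. The supremum is $O_p(n^{C\epsilon})$, with $C$ independent of $\epsilon$. Choose $\epsilon<1/(4C)$. All moments $\mathbf E\langle|u_n|^r\rangle_-$ are bounded, so removing the cutoff changes the left side by $o_p(1)$. It does the same to the right side, because its coefficients and $(Y_n,\omega_n)$ are tight. This proves (19).

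We have $\langle H\rangle=\langle He^{\ell_n}\rangle_-/\langle e^{\ell_n}\rangle_-$. By (19) and the polynomial lower bound on $\ell$, the denominator is bounded away from zero in probability. If $\langle|H|^4\rangle_-=O_p(1)$, the correction terms in (19) tend to zero, and so
$$\langle\phi_nH\rangle=\langle H\rangle_-\,\bar\phi+o_p(1). \tag{20}$$
For $H=A_-$, (19) and the quotient rule give
$$\operatorname{Cov}(\phi_n,\sqrt n\,G_-)=(\eta_n\cdot\nabla_\omega+v_-\cdot\nabla_V)\bar\phi+o_p(1).$$
Also $\sqrt n\,(G-G_-)=\mathrm iG_-t^T\dot\ell_n+O(|\dot\ell_n|^2/\sqrt n)$. Apply (20) to this difference, and use $\nabla_\vartheta\bar\phi=\overline{\nabla_\vartheta\phi}+\overline{\phi\dot\ell}-\bar\phi L_\vartheta$. The result is
$$\mathsf d\phi_n=\big(\kappa_-\,t\cdot\nabla_\vartheta+\eta_n\cdot\nabla_\omega+v_-\cdot\nabla_V\big)\bar\phi+o_p(1). \tag{21}$$

We also need that $V_n$, $\kappa_n$, $a_n$, $v_n$ and $\operatorname{Cov}(\Delta,G)$ differ from their leave-one-out versions by $o_p(1)$. Since $e^\ell$ is bounded, (15) gives $\|\widehat W-\widehat W_-\|=O_p(p^{-1/2})$. Both $\Delta-\Delta_-$ and $G-G_-$ have posterior $L^2$ norm $O_p(n^{-1/2})$. So we may replace $\widehat W,\Delta,G$ by $\widehat W_-,\Delta_-,G_-$ in these five statistics.

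The first two are then covered by (20). The last three become $\operatorname{Cov}(H,G_-)$, where $H$ is, respectively,
$$\sqrt n\,\widehat W_-^T(W-\widehat W_-),\qquad\sqrt n\,\{(W-\widehat W_-)^T(W-\widehat W_-)-V_-\},\qquad\Delta_- .$$
Each has fourth moment $O_p(1)$ under $\langle\cdot\rangle_-$. Applying (20) to $H$, $G_-$ and $HG_-$ proves the assertion.

**Step 3: Passing to the limit.** We first establish uniform integrability. Put $k_i^2=1+\langle|\nabla_u\phi_i|^2\rangle$. For coefficients $c_i$ depending only on the data, (15) gives
$$\operatorname{Var}\Big(\sum_ic_i\phi_i\Big)\le p^{-1}\|X\|_{\rm op}^2\sum_ic_i^2k_i^2 .$$
By duality and $\langle|A|^2\rangle\le n$, we have $\sum_i|\langle\phi_iA\rangle|^2/k_i^2\le n\|X\|_{\rm op}^2/p$. Exchangeability and $\mathbf E\|X\|_{\rm op}^2=O(p)$ show that $\langle\phi_nA\rangle/k_n$ is bounded in $L^2$. By Hölder's inequality, $\langle\phi_n'\rangle\,\mathsf d\phi_n$ is bounded in $L^{3/2}$ for all tempered $\phi,\phi'$.

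Let $\mathcal E_n$ consist of the five statistics of Step 2 and the Gram matrix of $(\widehat W_-,\operatorname{Re}D_-,\operatorname{Im}D_-)$. Pass to a subsequence on which $\mathcal E_n\Rightarrow\mathcal E$. Denote the limits of $V_n,\kappa_n,a_n,v_n$ by $V_\infty,\kappa,a,v_\infty$.

Given the first $n-1$ observations, the generating matrix $W^*$ has law $\langle\cdot\rangle_-$. By (15),
$$(W^*-\widehat W_-)^T(W^*-\widehat W_-)-V_-\to_p0,\qquad(W^*-\widehat W_-)^T(\widehat W_-,D_-)\to_p0 .$$
Also $W^{*T}W^*\to_pI$. The Gaussian vector $X_n$ is independent of all these matrices. Thus, conditionally on $\mathcal E$, the limit of $(\omega_n,\eta_n,Y_n)$ has the following law:

- $(\omega,\eta)$ is centered Gaussian, with $\mathbf E\omega\omega^T=I-V_\infty$ and $\mathbf E\omega\eta^T=a$;
- $Y$ is generated from $\omega$ as in (2), with $V_\infty$ in place of $V$ and with fresh randomness.

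The response law is continuous in total variation in $(\vartheta,u)$. We can therefore couple $Y_n=Y$ with probability tending to one, and no continuity in $y$ is needed.

Let $T_n$ be any bounded continuous function of the five statistics, and let $T$ be its limit. It is symmetric in the observations. By (20), (21) and uniform integrability,
$$\mathbf E\Big[\frac{T_n}n\sum_i\langle\phi_i'\rangle\langle\phi_i\rangle\Big]\to\mathbf E[T\bar\phi'\bar\phi], \tag{22}$$
$$\mathbf E\Big[\frac{T_n}n\sum_i\langle\phi_i'\rangle\,\mathsf d\phi_i\Big]\to\mathbf E\big[T\bar\phi'\,(\kappa t\cdot\nabla_\vartheta+\eta\cdot\nabla_\omega+v_\infty\cdot\nabla_V)\bar\phi\big]. \tag{23}$$

Apply (22) to (17), with $T$ an arbitrary bounded continuous function of $V_\infty$. By (13) and (14),
$$V_\infty=I-\gamma^{-1}V_\infty K(V_\infty)\quad\text{almost surely}.$$
Lemma 1 gives $V_\infty=V$. The subsequence was arbitrary, so $V_n\to_pV$.

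**Step 4: The linear system.** Now $(\omega,Y)$ is independent of $\mathcal E$, and $\mathbf E[\eta\mid\mathcal E,\omega,Y]=a^Tq^{-1}\omega$. Define
$$h=\mathbf E[T\kappa]\,t,\qquad\Lambda=q^{-1}\mathbf E[Ta],\qquad v=\mathbf E[Tv_\infty].$$
The limit in (23) equals $\mathbf E_*[\bar\phi'\,\delta\bar\phi]$, where
$$\delta=h\cdot\nabla_\vartheta+(\Lambda^T\omega)\cdot\nabla_\omega+v\cdot\nabla_V .$$
Note that $\delta L=\tau$, with (4) extended linearly to complex coefficients. Put
$$M_1=\gamma^{-1}\mathbf E_*[\omega\,\delta L_\omega^T],\qquad M_2=\gamma^{-1}\mathbf E_*[L_\omega\,\delta L_\omega^T],\qquad M_3=\gamma^{-1}\mathbf E_*[\delta L_{\omega\omega}].$$

Multiply (16) and (18) by $T_n/p$ and take limits of expectations. By (13),
$$\delta\bar u=\Lambda^T\omega+vL_\omega+V\delta L_\omega,\qquad\delta(\overline{ug^T}-\bar u\bar g^T)=vL_{\omega\omega}+V\delta L_{\omega\omega}.$$
Using (3) and (14), we obtain
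$$q\Lambda=M_1+VM_2,\qquad q\Lambda=(V^{-1}-I)v+M_2V,\qquad v=-v(V^{-1}-I)+VM_3 .$$
These equations give
$$M_1=q(\Lambda-V\Lambda V^{-1}+vV^{-1}),\qquad M_2=(q\Lambda+v-V^{-1}v)V^{-1},\qquad M_3=V^{-1}vV^{-1}.$$
Differentiating (5), with $v$ restricted to symmetric matrices, therefore shows that
$$\nabla_\Lambda\Pi=2M_1,\qquad\nabla_v\Pi=M_2+M_2^T+M_3 .$$
On the other hand, (14) and the formula for $L_V$ give
$$\mathbf E_*[\tau\,\omega L_\omega^T]=-\gamma M_1,\qquad2\mathbf E_*[\tau L_V]=-\gamma(M_2+M_2^T+M_3).$$
Hence $(\Lambda,v)$ is a stationary point of $\mathcal J_h$. In stacked coordinates, $J_3z+J_2h=0$.

For $T_n=1$ we have $h=\mathrm ie^{-t^TJ_0t/2}\,t$. Since $t$ is arbitrary, the range of $J_2$ lies in the range of $J_3$. This proves the first assertion of the theorem. Since $J_3$ is symmetric, it also shows that every solution $z$ satisfies $J_2^Tz=-J_2^TJ_3^+J_2h$. So for every choice of $T_n$,
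$$\mathbf E_*[\delta L_\vartheta]=-\mathbf E_*[L_\vartheta\tau]=-(J_1h+J_2^Tz)=-Jh. \tag{24}$$

**Step 5: Proof of (9).** We have
$$\operatorname{Cov}(\Delta,G)=\frac1n\sum_i\big\{\mathsf d\dot\ell_i-\mathrm i\langle G\,\nabla_\vartheta^2\ell_i\rangle t\big\}.$$
By (20), (23), (24) and $\mathbf E_*\nabla_\vartheta^2\ell=-J_0$, it follows that $\mathbf E[T_n\operatorname{Cov}(\Delta,G)]\to(J_0-J)h$. Equivalently, $\mathbf E[T_nR_n(t)]\to0$, where
$$R_n(t)=\operatorname{Cov}(\Delta,G)-\kappa_n(J_0-J)t .$$
For each coordinate $j$, choose $T_n$ to be the complex conjugate of $R_{n,j}/(1+|R_{n,j}|)$. This gives $R_n(t)\to_p0$. The convergence also holds in $L^1$, because $R_n(t)$ is bounded in $L^2$, locally uniformly in $t$.

The left side $\chi_n(t)$ of (9) satisfies $\chi_n(0)=1$ and
$$\nabla\chi_n(t)=-(J_0-J)t\,\chi_n(t)+\mathrm ie^{-\mathrm it^TS_n}R_n(t).$$
Integrate along the segment from $0$ to $t$. Dominated convergence gives (9), and in particular $J_0-J\succeq0$.

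**Step 6: Proof of part 2.** By (9) and $\Delta\Rightarrow N(0,J_0)$, we have $\mathbf Ee^{\mathrm it^TS_n}\to e^{-t^TJt/2}$. The moments of $S_n$ are bounded, so $\mathbf ES_nS_n^T\to J(\vartheta)$ along every sequence $\vartheta_n\to\vartheta$. A diagonal argument shows that $J$ is continuous.

For (10) we may assume $h_n\to h$. Put
$$\lambda(h,x)=\exp(h^Tx-h^TJ_0h/2).$$
By Taylor's formula, the likelihood ratio $\lambda_n$ of the complete data $(W,X,Y)$ is $\lambda(h,\Delta)+o_p(1)$. Both $\lambda_n$ and its weak limit have mean one, so $\lambda_n$ is uniformly integrable. The likelihood ratio of the observed data is $\langle\lambda_n\rangle$. For fixed $C$, (9) gives
$$\langle\lambda_n\wedge C\rangle=\mathbf E_\xi\big[\lambda\big(h,S_n+(J_0-J)^{1/2}\xi\big)\wedge C\big]+o_p(1),$$
with $\xi\sim N(0,I_d)$. Let $C\to\infty$ and use the tightness of $S_n$. Then $\langle\lambda_n\rangle=\exp(h^TS_n-h^TJh/2)+o_p(1)$, which is (10). ∎

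## C Proof of the theorem in Section 4

Let $P^\circ_\vartheta$ be the law of the sample when $B=UQ^{1/2}$, with $U$ uniform among the matrices satisfying $U^TU=I_k$. It is a mixture of members of $\mathcal P_\vartheta$. For fixed $U$ the Fisher information is $nJ_0$. Hence, locally in $\vartheta$,
$$\|P^\circ_\vartheta-P^\circ_{\vartheta'}\|_{TV}\le C\sqrt n\,|\vartheta-\vartheta'|. \tag{25}$$
Conditioning the Gaussian prior on $B^TB$ gives, for $\vartheta_n\to\vartheta$,
$$\bar P_{\vartheta_n}=\mathbf E\,P^\circ_{\vartheta_n+\zeta_n/\sqrt n},\qquad\zeta_n=\big(0,\sqrt n(B^TB-Q_n)\big)\Rightarrow N(0,\Omega/\gamma). \tag{26}$$
In particular, the pilot is $\sqrt n$-consistent for $\vartheta_n$ under $\bar P_{\vartheta_n}$.

**Lemma 3.** *Under Assumptions 1 to 5, $J\succ0$ and $\mathcal V\succ0$. Let $\vartheta_n\to\vartheta$ and $Z_n=J^{-1}S_n(\vartheta_n)$. Let $T_n$ be possibly randomized statistics in a Polish space, with $(T_n,Z_n)\Rightarrow(T,Z)$ under $\bar P_{\vartheta_n}$.*

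*Then $T_n$ converges in law under $P^\circ_{\vartheta_n+h/\sqrt n}$. The limit is obtained by drawing $Z\sim N(h,\mathcal V)$ and then drawing $T$ from its original conditional law given $Z$.*

**Proof.** Suppose $Jh=0$ with $h\neq0$. By (10), the total variation distance between $\bar P_\vartheta$ and $\bar P_{\vartheta+ch/\sqrt n}$ tends to zero for every $c$. It then does so for some $c_n\to\infty$ with $c_n=o(\sqrt n)$. This contradicts the rate of the pilot, so $J\succ0$.

For continuous $\varphi$ with $|\varphi|\le1$, let $e_n(h)$ be the mean of $\varphi(T_n,Z_n)$ under $P^\circ_{\vartheta_n+h/\sqrt n}$. By (25), every subsequence has a further subsequence converging locally uniformly to a function $e$. This limit is bounded by one, and its Lipschitz constant has a bound independent of $\varphi$.

Put $\tilde\varphi(z)=\mathbf E[\varphi(T,Z)\mid Z=z]$. Compute the limiting mean of $\varphi(T_n,Z_n)$ under $\bar P_{\vartheta_n+h/\sqrt n}$ in two ways: by (26), and by (10) with Le Cam's third lemma. This gives
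$$e*N(0,\Omega/\gamma)=\tilde\varphi*N(0,J^{-1}). \tag{27}$$
Convolution with a Gaussian law, degenerate or not, is injective on bounded continuous functions. Indeed, one may convolve further with $N(0,I)$ and use completeness of the normal location family.

For $\varphi=e^{\mathrm is^TZ}$, equation (27) forces $e(h)=e^{\mathrm is^Th-s^T\mathcal Vs/2}$. The Lipschitz bound gives $|s|e^{-s^T\mathcal Vs/2}\le C$ for all $s$, so $\mathcal V\succ0$. For general $\varphi$, (27) now gives $e=\tilde\varphi*N(0,\mathcal V)$, as claimed. ∎

**Proof of Theorem 2.** By monotone convergence, it suffices to treat bounded $w$. Fix $c$, and take a subsequence attaining the lower limit in (11). Regard $\sqrt n\{T_n-\psi(\vartheta)\}$ as an element of $[-\infty,\infty]$. Pass to a further subsequence on which it converges jointly with $Z_n$ under $\bar P_\vartheta$.

The supremum over $\mathcal P_{\vartheta'}$ is at least the risk under $P^\circ_{\vartheta'}$. By Lemma 3, the lower limit is therefore at least the minimax risk for estimating $\dot\psi^Th$ from $Z\sim N(h,\mathcal V)$, over $|h|\le c$. As $c\to\infty$, this risk tends to the right side of (11). This is the standard consequence of Anderson's lemma and normal priors of growing variance [27, Chapter 8].

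If $T_n$ is regular, it has the same limit law under the mixtures $P^\circ$. Lemma 3 then gives a randomized estimator of $\dot\psi^Th$ from $N(h,\mathcal V)$ whose error law does not depend on $h$. Every such law is a convolution with $N(0,\dot\psi^T\mathcal V\dot\psi)$ [27, Proposition 8.4]. ∎

## D Proofs of the theorems in Section 5

**Proof of Theorem 3.** Let $\vartheta_n'=\vartheta_n+h_n/\sqrt n$ with $h_n$ bounded. By (10), $\bar P_{\vartheta_n}$ and $\bar P_{\vartheta'_n}$ are mutually contiguous. Expand the likelihood ratio between $\vartheta_n'+s/\sqrt n$ and $\vartheta_n'$ by (10), once around $\vartheta_n'$ and once around $\vartheta_n$. Comparing the expansions gives
$$S_n(\vartheta_n')=S_n(\vartheta_n)-Jh_n+o_p(1).$$
The Monte Carlo error at $\vartheta_n'$ has second moment $O(1/N_n)$ under $\bar P_{\vartheta_n'}$. It is thus $o_p(1)$ under both laws.

With probability arbitrarily close to one, the rounded pilot is one of boundedly many grid points of this form. Since $J$ is continuous,
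$$\sqrt n(\widehat\vartheta-\vartheta_n)=Z_n+o_p(1)\quad\text{under }\bar P_{\vartheta_n}.$$
Lemma 3 gives the limit $N(0,\mathcal V)$ under $P^\circ_{\vartheta_n}$.

The conditional law of $\widehat\vartheta$ depends on the data only through $(XX^T,Y)$. This pair has the same law under all members of $\mathcal P_{\vartheta_n}$, so the limit also holds under $P_n$. The other assertions follow from the delta method and the continuity of $\mathcal V$. ∎

**Proof of Theorem 4.** Let $\bar X$ be the average of the $X_i$. Put
$$X_i^c=X_i-\bar X,\qquad x=\sqrt n\,\bar X,\qquad J'=(J^{-1}+\Gamma q\Gamma^T)^{-1}.$$
We first prove (9) and (10) for the reduced data $(X^c,Y)$, with $J'$ and $S_n'=\mathbf E[\Delta\mid X^c,Y]$ in place of $J$ and $S_n$.

*A reference law.* Let $P^c$ be the law of $(W,X,Y)$ when $Y_i$ is generated at $\vartheta_n$ from $u_i^c=W^TX_i^c$. Define $\Delta^c$ by using $u_i^c$ in (8). Under $P^c$, the vector $x\sim N(0,I_p)$ is independent of $(W,X^c,Y)$.

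We have $u_i=u_i^c+W^Tx/\sqrt n$. By Assumption 6 and Taylor's formula, the complete-data likelihood ratio of $\bar P_{\vartheta_n+h/\sqrt n}$ to $P^c$ is
$$\lambda(h+\Gamma W^Tx,\Delta^c)+o_p(1).$$
Its weak limit is positive and has mean one. So the ratio is uniformly integrable, and the laws are mutually contiguous.

Let $\widehat W_c$ be the posterior mean under $P^c$, and put $M=\widehat W-\widehat W_c$. By (15) and contiguity, both $M^T(W-\widehat W)$ and $M^T(W-\widehat W_c)$ are $o_p(1)$. Hence $\|M\|\to_p0$, and the analogue of $V_n$ under $P^c$ also tends to $V$.

Apply Lemma 2 with $H=e^{\mathrm it^T\Delta^c}$. Given $(X,Y)$, the vector $W^Tx$ is asymptotically $N(b_n,V)$ and independent of $\Delta^c$, where $b_n=\widehat W_c^Tx$. Given only $(X^c,Y)$, it is asymptotically $N(0,I)$ and independent of $\Delta^c$.

*The two likelihoods.* Pass to a subsequence on which $b_n$ and the posterior law of $\Delta^c$ converge jointly in law, to $b$ and a random probability measure $m$. Define
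$$F(h)=\int\mathbf E_\xi\,\lambda(h+\Gamma V^{1/2}\xi,s)\,m(ds).$$
Truncate as in Step 6 of Appendix B. Relative to $P^c$, the likelihood ratios of $(X,Y)$ converge in finite-dimensional distributions to $F(h+\Gamma b)$. Those of $(X^c,Y)$ converge to $\{F*N(0,\Gamma q\Gamma^T)\}(h)$.

The function $F$ is a Laplace transform multiplied by the exponential of a fixed quadratic. It is almost surely finite on a dense set, hence finite and continuous everywhere. By (10) and contiguity, $\log F$ is a quadratic polynomial with Hessian $-J$. Therefore $\log\{F*N(0,\Gamma q\Gamma^T)\}$ is quadratic with Hessian $-J'$.

By contiguity, the reduced log-likelihood is also asymptotically quadratic with Hessian $-J'$ under $\bar P_{\vartheta_n}$. Under this law, let $m'$ be any subsequential limit of the conditional law of $\Delta$ given $(X^c,Y)$. The reduced likelihood ratio converges to $\int\lambda(h,s)\,m'(ds)$. Uniqueness of Laplace transforms shows that $m'$ is normal with covariance $J_0-J'$. By uniform integrability, its mean is the limit of $S_n'$. This proves (9) for the reduced data, and Step 6 gives (10).

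*The lower bound.* Equations (25) and (26) remain true for the reduced data. So Lemma 3 and Theorem 2 hold for them, with the matrix
$$J'^{-1}-\Omega/\gamma=\mathcal V+\Gamma q\Gamma^T .$$
Give $\mu$ the prior $N(0,r_n^2I_p)$ with $r_n\to\infty$. The only observation beyond the reduced data is $\bar X+\mu$. Replacing it by an independent $N(0,r_n^2I_p)$ vector changes the joint law by at most $\mathbf E|\bar X|/r_n\to0$ in total variation, uniformly in $(\theta,B)$. Thus every estimator is asymptotically a randomized estimator based on the reduced data, and both parts of Theorem 2 follow.

*Attainment.* Apply the pilot to the covariates $X_i^c+x'/\sqrt n$, where $x'\sim N(0,I_p)$ is fresh. Under $P^c$, this modified sample has the same law as $(X,Y)$. Two applications of contiguity show that the pilot remains $\sqrt n$-consistent under $\bar P_{\vartheta_n}$.

Round it as before, and use $S_n'$ and $J'$ in (12). The law of the resulting estimator depends neither on $\mu$ nor on the directions of $B$. The proof of Theorem 3 now applies with $S_n'$ and $J'$. ∎
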